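\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\C{\mathbb{C}}
\def\F{\mathbb{F}}
\def\bbH{\mathbb{H}}
\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\Z{\mathbb{Z}}
\def\CH{\mathcal{H}}
\def\CS{\mathcal{S}}
\def\CY{\mathcal{Y}}

\begin{document}

\title[Exotic diffeomorphisms of mapping tori]{Exotic diffeomorphisms of the
$4$-torus and of $4$-manifolds fibring over the circle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A congruence for the degrees of twisted monopole maps shows that one
diffeomorphism of the $4$-ball stays nontrivial in many closed
$4$-manifolds. As a consequence, the $4$-torus and all closed oriented
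$4$-manifolds fibring over the circle carry an exotic diffeomorphism, in each
of their smooth structures.
\end{abstract}
\maketitle

\section{Introduction}

A diffeomorphism of a $4$-manifold is called exotic if it is isotopic to the
identity through homeomorphisms, but not through diffeomorphisms. The first
examples are due to Ruberman \cite{Ru}. For a long time the known examples
lived on manifolds assembled for the purpose, such as connected sums.
Recently Kang, Park and Taniguchi \cite{KPT} found exotic diffeomorphisms of
$S^4$ and of the $K3$-surface, in every smooth structure. They raise the
question whether the same holds for a given smoothable topological
$4$-manifold.

To my knowledge this was open for the $4$-torus, even with its standard smooth
structure. The present paper answers the question for the torus, and for all
closed oriented $4$-manifolds which fibre over the circle.

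One result of \cite{KPT} is used as input: \emph{the standard $S^4$ has a
smooth involution $\tau$ whose fixed set is a $2$-sphere and whose Miyazawa
degree is $3$.} The definition of this degree is recalled before
\ref{sphere}. Fix a diffeomorphism $f$ which is isotopic to $\tau$ and
supported in a ball. Implanting it in an oriented ball of an oriented
$4$-manifold $X$ gives a diffeomorphism $f_X$. By the Alexander trick, $f_X$
is topologically isotopic to the identity.

\begin{theorem}\label{main}
Let $X$ be a closed, connected, oriented, smooth $4$-manifold. Suppose a
connected finite regular covering $Y$ of $X$ carries a spin structure and a
homomorphism $\rho:\pi_1(Y)\to\Z/4$, both preserved up to isomorphism by the
deck transformations, such that
$$H^2(Y;\ell)=0$$
for the flat real line bundle $\ell$ with holonomy $(-1)^\rho$. Then $f_X$ is
exotic. Moreover, if $g$ is a metric of positive scalar curvature on $X$, then
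$g$ and $f_X^*g$ lie in different components of the space of such metrics.
\end{theorem}

The manifold $X$ itself need not be spin, and the covering may have even
degree. This makes the hypothesis easy to meet.

\begin{corollary}\label{algebraic}
Let $X$ be a closed, connected, oriented, smooth $4$-manifold of Euler
characteristic zero. If there is an epimorphism $u:\pi_1(X)\to\Z$ with
finitely generated kernel, then both conclusions of \ref{main} hold for $X$.
\end{corollary}

Indeed, let $X_u$ be the infinite cyclic covering, with generating deck
transformation $t$. Since $H_1(X_u;\F_2)$ is finite, the homology of $X$ with
coefficients in the field $\F_2(t)$ vanishes in degrees $0$ and $1$. It
vanishes in degrees $3$ and $4$ by duality, and then in degree $2$ because of
the Euler characteristic. So $H_2(X_u;\F_2)$ is finite. Each of its elements
is therefore fixed by arbitrarily high powers of $t$, has two disjoint
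representatives, and has self-intersection zero. Thus $X_u$ is spin. A power
of $t$ preserves one of its finitely many spin structures, which then descends
to a finite regular covering $X'$ of $X$.

Let $X''$ be the covering of $X'$ with group $H_1(X';\F_2)$. It is regular
over $X$. All spin structures of $X'$ pull back to the same one on $X''$, so
this one is preserved by the deck transformations over $X$. Write
$u(\pi_1X'')=k\Z$ and let $Y_m$ be the covering with fundamental group
$\pi_1X''\cap u^{-1}(2^mk\Z)$. The numbers $b_1(Y_m)$ are nondecreasing and
bounded, so $b_1(Y_{m+1})=b_1(Y_m)$ for some $m$. Put $Y=Y_m$ and
$\rho=u/(2^mk)$ modulo $4$. The double covering defined by $\ell$ is
$Y_{m+1}$, whence $H^0(Y;\ell)=H^1(Y;\ell)=0$. Duality and the Euler
characteristic give $H^2(Y;\ell)=0$.

The hypotheses of \ref{algebraic} depend only on the homotopy type, and a
bundle over the circle satisfies them.

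\begin{corollary}\label{torus}
A closed smooth $4$-manifold admits an exotic diffeomorphism if it is homotopy
equivalent to a closed, connected, oriented $4$-manifold fibring over the
circle. In particular this holds for $T^4$, for $S^2\times T^2$ and for
$S^1\times M$, where $M$ is any closed oriented $3$-manifold, in every smooth
structure.
\end{corollary}

\begin{corollary}\label{symplectic}
A closed, connected symplectic $4$-manifold with torsion first Chern class and
$b_1>0$ admits an exotic diffeomorphism.
\end{corollary}

Indeed, a finite regular covering $X'$ has vanishing first Chern class and so
is spin. By the theorem of Bauer \cite{B2} and Li \cite{Li}, every finite
covering of $X'$ has Euler characteristic zero and $b_1\le4$. The second
paragraph of the argument for \ref{algebraic} now applies to any epimorphism
$u$.

\begin{remark}
The hypothesis of \ref{main} forces the signature to vanish. It fails for
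$\C P^2$ and $S^2\times S^2$, and the question of \cite{KPT} about these two
manifolds remains open.
\end{remark}

\begin{question}
Is $f_X$ exotic for every closed oriented aspherical $4$-manifold $X$? Is it
exotic for hyperbolic $X$?
\end{question}

The closest earlier result is that of \cite{KPT}, which covers
$\F_2$-homology spheres and homotopy $K3$-surfaces. It evaluates an invariant
of Lin and Mukherjee \cite{LM} on a branched covering involution in terms of
Miyazawa's degree \cite{Mi}. For $Y=X=S^4$ the computation below is a version
of that evaluation. An exotic diffeomorphism of $S^4$ was also announced by
Gabai, Gay and Hartman \cite{GGH}. Konno, Lin, Mukherjee and
Mu\~noz-Ech\'aniz \cite{KLMM} have constructed examples on certain closed
aspherical manifolds. Dehn twists on sums of two $K3$-surfaces and of two
homology tori were treated in \cite{KM} and \cite{Q}.

The proof takes its idea from Bauer's paper \cite{B2}. There, quaternionic
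symmetry and the behaviour of the monopole map on fixed points determine the
parity of a degree, so that the parity can be read off from a model. Here the
equations are twisted by $\ell$, which removes the second cohomology and leaves
a subgroup of order four of $Pin(2)$. Together with the deck transformations,
it generates a finite group of symmetries. The mapping torus of $f_X$ then has
a degree in equivariant $KO$-theory. Although the monopole map of $Y$ is
unknown, its fixed points force certain parities of this degree to be odd. No
product family has these parities.

The twisted equations are a special case of Nakamura's $Pin^-(2)$-monopole
equations \cite{Na}. Deck transformations were combined with the monopole map
by Bryan \cite{Br} and Szymik \cite{Sz}, among others. The rotation used in
the gluing lemma \ref{gluing} comes from Bauer's connected sum theorem
\cite{B1}, which was extended to families in \cite{To} and to
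$Pin^-(2)$-monopoles in \cite{Wu}. As the group here permutes the summands, a
proof of the version needed is included.

\section{Proof of the main theorem}

Let $C\cong\Z/4$ be generated by $j\in Pin(2)=\T\cup j\T\subset\bbH$. A
\emph{twisted spin structure} on an oriented Riemannian $4$-manifold $W$ is a
lift of the frame bundle to the group $(Spin(4)\times C)/\{\pm1\}$. A spin
structure and a principal $C$-bundle together define one. As for spin
structures, the notion does not depend on the metric. The central subgroup $C$
acts by automorphisms, and for connected $W$ these are all the automorphisms
over the identity.

The representations $h\mapsto g_\pm h\gamma^{-1}$ on $\bbH$, for
$(g_+,g_-)\in Spin(4)$ and $\gamma\in C$, define spinor bundles $S^\pm$ with a
Dirac operator $D$. The sign representation of $C$ defines a flat real line
bundle $\ell$. Since $i$ and $j$ anticommute, right multiplication by $i$ is a
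map $\ell\otimes S^\pm\to S^\pm$. For an $\ell$-valued form $b$, write
$b\cdot\phi$ for Clifford multiplication followed by this map. Define
$q:S^+\to\Lambda^+\otimes\ell$ by
$$\langle q(\phi),b\rangle=\langle b\cdot\phi,\phi\rangle .$$
Fibrewise $q$ is a multiple of the Hopf map, so $|q(\phi)|^2=c|\phi|^4$ with a
constant $c>0$.

We allow $W$ to be disconnected and to have finitely many cylindrical ends
$S^3\times[0,\infty)$, where $S^3$ is the round unit sphere. Adding a point to
each end gives a closed manifold $\overline W$, and we always assume
$H^2(\overline W;\ell)=0$. A \emph{weight} is a smooth function $v\ge0$ which
vanishes on the ends and is positive wherever the scalar curvature $s$
satisfies $s\le0$. The operator $\Delta=d^+d^*$ on $\ell$-valued self-dual
forms will turn out to be invertible. So $P=d^*\Delta^{-1}$ is a right inverse
of $d^+$, and we can eliminate the connection from the monopole equations:
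$$F_W:L^2_3(S^+)\to L^2_2(S^-),\qquad
F_W(\phi)=D\phi+P\bigl(v\,q(\phi)\bigr)\cdot\phi .$$
This map commutes with all automorphisms of the data. The same formula is used
when $W$ is a bundle over the circle which is a product along the ends.

\begin{notation}
Let $B$ be a point or a circle, and let $K$ be a finite group containing $C$
as a central subgroup and acting trivially on $B$.
\begin{enumerate}
\item Let $\CH_0,\CH_1$ be Hilbert $K$-bundles over $B$ on which $j^2$ acts as
minus the identity. We use $j$ as their complex structure. A {\rm pole map} is
an equivariant fibrewise map $F:\CH_0\to\CH_1$ with bounded zero set, which is
the sum of a linear Fredholm map and a compact map. Its {\rm index} is the
index in $R(K)$ of the linear part in one fibre.
\item {\rm Equivalence} of pole maps, written $\sim$, is generated by
isomorphisms of the bundles, by adding linear isomorphisms, and by homotopies
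through maps of the form Fredholm plus compact. A homotopy is required to have
no zeros on the boundary of some ball bundle whose interior contains the zeros
of its two ends.
\item For a $C$-equivariant pole map $F$, let $NF$ be the $K$-equivariant pole
map between the induced bundles $\R[K]\otimes_{\R[C]}\CH_i$ which is
$k\otimes\phi\mapsto k\otimes F(\phi)$ on each summand. Performing a homotopy
in all summands at once shows that $N$ respects equivalence.
\end{enumerate}
\end{notation}

\begin{lemma}\label{analysis}
Let a finite group $K\supset C$ act on $W$ by automorphisms of the data.
\begin{enumerate}
\item The operator $D$ is Fredholm, and $\Delta:L^2_{k+2}\to L^2_k$ is
invertible for all $k\ge0$.
\item $F_W$ is a pole map. Its zeros are bounded in terms of the data outside
the cylindrical parts of $W$ and the norms of $P:L^2_k\to L^2_{k+1}$ for
$k\le2$.
\item If $W$ is closed, the equivalence class of $F_W$ does not depend on
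metric and weight.
\item If $s>0$ and $v=0$, then $F_W$ is a linear isomorphism.
\end{enumerate}
\end{lemma}

\begin{proof}
On a cylinder $s=6$, and the Weitzenb\"ock formulas read
$D^2=\nabla^*\nabla+\frac32$ and $2\Delta=\nabla^*\nabla+2$. So both operators
are Fredholm on $W$. The operator $\Delta$ is self-adjoint, and its kernel
consists of closed self-dual $L^2$-forms. These conditions are conformally
invariant, and $W$ is conformal to $\overline W$ with finitely many points
removed. A cut-off function for an $\varepsilon$-ball has gradient of
$L^2$-norm $O(\varepsilon)$. Hence such a form is weakly closed on
$\overline W$, so it is harmonic and vanishes. This proves (1).

As $\phi$ ranges over a bounded set, $vq(\phi)$ is bounded in $L^2_3$ and has
fixed compact support. So $a=P(vq(\phi))$ ranges over a precompact subset of
$L^2_3$. Multiplication by a fixed element of $L^2_3$ is a compact map
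$L^2_3\to L^2_2$. Thus $F_W-D$ is compact.

A zero $\phi$ of $F_W$ is smooth and tends to zero along the ends. It lies in
the kernel of the Dirac operator coupled to $a$, and $d^+a=vq(\phi)$. Therefore
$$\tfrac12d^*d|\phi|^2+|\nabla_a\phi|^2+\tfrac s4|\phi|^2+cv|\phi|^4=0 .$$
At a nonzero maximum of $|\phi|$ we get $\frac s4+cv|\phi|^2\le0$. This bounds
$|\phi|$, since $v$ is bounded below on the compact set $\{s\le0\}$.
Integrating the identity and using $s=6$ on the cylindrical parts bounds
$\phi$ in $L^2$. Now the equations $a=P(vq(\phi))$ and $D\phi=-a\cdot\phi$ give
successive bounds for
$$a\in L^2_1,\quad \phi\in L^2_1\cap L^4_1,\quad a\in L^2_2,\quad
\phi\in L^2_2,\quad a\in L^2_3,\quad\phi\in L^2_3 .$$
The elliptic and Sobolev constants depend only on the local geometry. This
proves (2).

For (3), change the weight linearly to $1$ and then change the metric. The
bounds are uniform along these paths. Part (4) is Lichnerowicz's theorem.
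\end{proof}

Suppose the ends of $W$ are grouped into ordered pairs. Suppose further that
the two cross-sections in each pair are identified, together with their
twisted spin structures, by an orientation reversing isometry, and that $K$
respects all this. Let $W_T$ be the closed manifold, or bundle, in which each
pair of ends is replaced by a neck $S^3\times[0,2T]$. It inherits a weight.

\begin{lemma}\label{gluing}
For large $T$ one has $F_{W_T}\sim F_W$.
\end{lemma}

\begin{proof}
For each pair use a coordinate $t$ which ranges over $[0,\infty)$ on the first
end, over $(-\infty,2T]$ on the second end, and over $[0,2T]$ on the neck. Let
$Z$ consist of one cylinder $S^3\times\R$ for each pair. Both $D$ and $\Delta$
are invertible on $Z$. Choose a function $\vartheta(t)$ which is $0$ for
$t\le T/2$ and $\pi/2$ for $t\ge3T/2$, with $k$-th derivative $O(T^{-k})$.

Given spinors or forms $\phi$ on $W_T$ and $\psi$ on $Z$, define
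$U(\phi,\psi)$ on $W$ to be $\phi$ outside the ends, and to be
$$\cos\vartheta\,\phi+\sin\vartheta\,\psi
\qquad\text{and}\qquad
\sin\vartheta\,\phi-\cos\vartheta\,\psi$$
on the first and the second end of a pair, respectively. Then $U$ is an
equivariant isomorphism on each $L^2_k$, and $U$ and $U^{-1}$ are bounded
independently of $T$. It conjugates the operators $D$, $d^*$, $\Delta$ of
$W_T\sqcup Z$ into those of $W$, up to compactly supported errors of lower
order and of norm $O(1/T)$. In particular, the operator $P$ of $W_T\sqcup Z$
is uniformly bounded, and its conjugate differs from the operator $P$ of $W$
by $O(1/T)$.

Put $F'_T=U(F_{W_T}\oplus D_Z)U^{-1}$. This is a compact perturbation of the
Dirac operator of $W$, and it is equivalent to $F_{W_T}$. By
\ref{analysis}(2), there is a ball whose interior contains the zeros of $F_W$
and of $F'_T$ for all large $T$.

We claim that $F'_T\to F_W$ uniformly on this ball. The linear parts converge.
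Let $\Phi=U(\phi,\psi)$ lie in the ball. The form $vq(\Phi)=vq(\phi)$ is
supported outside the ends. Applying $P$ to it on $W$ and on $W_T$ gives forms
$a$ and $a_T$ with $U(a_T,0)=a+O(1/T)$ in $L^2_3$. Let $W'$ be obtained from
$W$ by truncating all ends at length $T/2$. It is also a part of $W_T$, and
$U$ is the identity there. On $W'$ the products $a\cdot\Phi$ and
$U(a_T\cdot\phi,0)$ therefore differ by $O(1/T)$. The forms $a$ range over a
precompact subset of $L^2_3(W)$, so their norms outside $W'$ tend to zero
uniformly. The same then holds for the $a_T$, and hence for both products. The
claim follows.

A compact perturbation of a Fredholm operator is proper on closed bounded
sets. So $\|F_W\|$ has a positive lower bound on the boundary of the ball. For
large $T$, the segment from $F_W$ to $F'_T$ has no zeros there.
\end{proof}

Next we attach a degree to a pole map $F$ of index zero. Finite dimensional
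approximation on a large ball (\cite{BF}; see \cite{To}, section 2, for this
form) gives a fibrewise $K$-map $S^{E_0}\to S^{E_1}$ between the one-point
compactifications of two complex $K$-vector bundles over $B$. Its stable class
depends only on the equivalence class of $F$. Complex $K$-bundles over $B$ are
products. After suspending, we may thus identify both bundles with
$B\times E$, where $E$ is four times a complex representation on which $j$
acts as $i$. Then $E$ has real dimension divisible by $8$, and the action lifts
to $Spin(E)$. By \cite{At}, section 6, $KO_K(B\times E)$ is a free
$KO_K(B)$-module on the Bott class $\beta$. The \emph{degree}
$\delta(F)\in KO_K(B)$ is defined by
$$F^*\beta=\delta(F)\,\beta .$$
Let $L$ denote the M\"obius line bundle over the circle, with trivial
$K$-action.

\begin{lemma}\label{degree}
Let $F$ be a pole map of index zero.
\begin{enumerate}
\item Over a point, $\delta(F)\in RO(K)$ depends only on the equivalence class
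of $F$. Over the circle, the same holds up to multiplication by $L$.
\item Over a point, the character of $\delta(F)$ at $k\in K$ is the mapping
degree of the restriction of $F$ to the $k$-fixed subspaces, taken with the
complex orientations. It equals $1$ if $j^2$ is a power of $k$, and it is
always congruent to $1$ modulo $4$.
\item Suppose $F$ is defined over a point and is equivariant, of index zero,
for $K\times\langle t\rangle$ with $t$ of finite order. Form the mapping torus
of $t$, a $K$-equivariant pole map over the circle. Its degree is the mapping
torus of $t$ acting on $\delta(F)\in RO(K\times\langle t\rangle)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suspension does not change the degree, since Bott classes multiply. Two
identifications with $B\times E$ differ by a map from $B$ to the group of
$K$-linear automorphisms of $E$. These are complex linear, so this group is
connected and retracts to a product of unitary groups. A loop of isometries
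in it, based at the identity, lifts to a path in $Spin(E)$ which commutes with
$K$ and ends at $\pm1$. The element $-1$ acts as minus the identity on the spin
modules which define $\beta$. So the loop multiplies $\beta$ by $1$ or by $L$.
This proves (1).

The first assertion of (2) is tom Dieck's character formula for the $K$-theory
degree (\cite{tD}, compare \cite{Br}), in the case where source and target are
the same representation. If $j^2$ is a power of $k$, then $k$ fixes only the
poles $0$ and $\infty$ of $S^E$, and the map is the identity on them. In
general, let $d$ be the degree on the $k$-fixed sphere. The restricted map is
$C$-equivariant, and its degree in $RO(C)$ has character values $d,1,1,1$. The
multiplicity $(d+3)/4$ of the trivial representation is an integer, so
$d\equiv1$ modulo $4$.

For (3), choose the approximation and the Bott class equivariantly for
$K\times\langle t\rangle$. The mapping torus of $\beta$ is a generator for the
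mapping torus of $E$. It differs from the generator given by a trivialization
by a unit. This unit cancels when the same trivialization is used for source
and target.
\end{proof}

The congruence in \ref{degree}(2) plays the part of the parity statement for
quasipole maps in \cite{B2}. The part of the model map is taken by the
$4$-sphere.

Give $S^4$ its spin structure, a $\tau$-invariant metric and the weight $1$.
The map $F_{S^4}$ commutes with $Pin(2)$ and with either spin lift
$\tilde\tau$ of $\tau$. Since $\tau$ fixes a surface, $\tilde\tau^2=-1$. Thus
$I=j\tilde\tau$ is an involution. The Miyazawa degree of $\tau$ is the absolute
value of the mapping degree of the $I$-invariant part of the usual monopole map
$$(a,\phi)\mapsto\bigl(d^*a,\ d^+a-q(\phi),\ D\phi+a\cdot\phi\bigr),$$
whose first component is taken in the functions of mean zero. By \cite{KPT},
sections 4 and 5, it equals $3$ for our $\tau$, the deck transformation of the
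double covering branched along a Cappell--Shaneson knot.

\begin{lemma}\label{sphere}
The map $F_{S^4}$ has index zero for the group generated by $j$ and
$\tilde\tau$. The character of its degree is $-3$ at $\pm I$ and $1$ at the
other six elements.
\end{lemma}

\begin{proof}
The index vanishes by the equivariant index theorem, because the signature and
the self-intersection number of the fixed sphere are zero. Every element other
than $1$ and $\pm I$ has $-1$ as a power. The approximating self-map can be
chosen to commute with the circle $\T$, which acts freely away from the poles.
Its mapping degree is then congruent to $1$ modulo the order of every finite
subgroup of $\T$, and so equals $1$.

Substituting $a=a'+Pq(\phi)$ turns the usual monopole map into
$$(a',\phi)\mapsto\bigl(d^*a',\ d^+a',\ F_{S^4}(\phi)+a'\cdot\phi\bigr).$$
The first two components form a linear isomorphism. So the term $a'\cdot\phi$
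can be scaled to zero without changing the zero set. Hence the $I$-invariant
part of $F_{S^4}$ has degree $\pm3$. Multiplication by $i$ interchanges the
fixed spaces of $I$ and $-I$, so the same is true for $-I$. The congruence in
\ref{degree}(2) determines the sign.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Give $Y$ the twisted spin structure defined by its spin structure and by
$j^\rho$. By hypothesis, every deck transformation lifts to it. The lifts form
a central extension $\hat K$ of the deck group by $C$. Let $\Gamma$ be a Sylow
$2$-subgroup of the deck group, of order $n$ and odd index $r$. Its preimage
$K\subset\hat K$ is a $2$-group of order $4n$.

The signature of $Y$ equals its signature with coefficients in $\ell$, which is
zero. So $D$ has numerical index zero. The elements of $\hat K$ outside $C$ act
on $Y$ without fixed points. By the equivariant index theorem, $F_Y$ has index
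zero in $R(\hat K)$ for any invariant metric and weight. Write $\delta_Y$ for
its degree.

Let $\Lambda$ be the set of homomorphisms $\lambda:K\to\{\pm1\}$. For
$\delta\in KO_K(S^1)$, the virtual bundle $\mathrm{Hom}_K(\lambda,\delta)$ has
a rank $m_\lambda(\delta)\in\Z$ and a first Stiefel--Whitney number
$\nu_\lambda(\delta)\in\Z/2$. They satisfy
\begin{equation}\label{twist}
\nu_\lambda(\delta L)=\nu_\lambda(\delta)+m_\lambda(\delta).
\end{equation}
Let $m_\lambda$ denote the multiplicity of $\lambda$ in $\delta_Y|_K$.

The diffeomorphism $f_X$ has a lift to $Y$ which is supported in $rn$ balls.
This in turn has a unique lift $\tilde f$ to the twisted spin structure which
is the identity outside the balls. By uniqueness, $\tilde f$ commutes with
$\hat K$. Let $\CY$ be its mapping torus, a bundle over the circle with
fibrewise $K$-action. We will compute the numbers $\nu_\lambda$ for $F_\CY$,
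and then compare with what an isotopy would give.

\smallskip
Let $\CS$ be the mapping torus of $f$ on $S^4$, with the spin lift which is the
identity outside the supporting ball. Then $\CY$ is the fibrewise connected sum
of $S^1\times Y$ with $rn$ copies of $\CS$, which $\Gamma$ permutes in $r$ free
orbits. Let $Y^\circ$ and $\CS^\circ$ be the summands, punctured and provided
with cylindrical ends. By \ref{gluing} and \ref{analysis}(3),
$$F_\CY\sim F_{Y^\circ}\oplus(NF_{\CS^\circ})^{\oplus r},$$
where the first summand is constant over the circle. The space $\R^4$ has a
metric of positive scalar curvature with a cylindrical end, and with the weight
$0$ its pole map is a linear isomorphism. Capping off the ends with copies of
it, \ref{gluing} gives $F_{Y^\circ}\sim F_Y$ and $F_{\CS^\circ}\sim F_\CS$.
Finally, $f$ is isotopic to $\tau$. So $\CS$ is isomorphic to the mapping torus
of one of the spin lifts $\tilde\tau$.

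Altogether, $F_\CY$ is equivalent to the mapping torus of $t$ acting on
$$F'=F_Y\oplus(NF_{S^4})^{\oplus r}.$$
Here $t$ has order $4$, acts trivially on the first summand, and acts as
$\tilde\tau$ on each sphere. The map $F'$ has index zero for
$K\times\langle t\rangle$.

We compute the character of $\delta(F')$ at $(k,t^b)$ by \ref{degree}(2). Let
$p$ be the order of the image of $k$ in $\Gamma$. The element $k$ permutes the
spheres in $rn/p$ cycles of length $p$. The fixed part of each cycle is a copy
of the fixed part of $k^p\tilde\tau^{bp}$ on a single sphere. If $p>1$, then
$p$ is even and this element lies in $C$. If $p=1$, it equals $\pm I$ exactly
when $k=\pm j$ and $b$ is odd. Moreover $\delta_Y(\pm j)=1$. So \ref{sphere}
gives
$$\delta(F')(k,t^b)-\delta_Y(k)=
\begin{cases}
(-3)^{rn}-1&\text{if $k=\pm j$ and $b$ is odd,}\\
0&\text{otherwise.}
\end{cases}$$
In particular, the difference does not depend on the unknown map $F_Y$.

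Let $\delta_f\in KO_K(S^1)$ be the mapping torus of $t$ on $\delta(F')$. By
\ref{degree}(3), it is a degree of $F_\CY$. The number $\nu_\lambda(\delta_f)$
is the parity of the multiplicity in $\delta(F')$ of the character
$(k,t^b)\mapsto\lambda(k)(-1)^b$. This character does not occur in $\delta_Y$,
on which $t$ acts trivially. The group $K\times\langle t\rangle$ has order
$16n$, and $\lambda(-j)=\lambda(j)$. So the multiplicity is
$$\lambda(j)\,\frac{1-(-3)^{rn}}{4n}.$$
Since $-3\equiv5$ modulo $8$, the largest power of $2$ dividing $1-(-3)^{rn}$
is exactly $4n$. Therefore
\begin{equation}\label{odd}
\nu_\lambda(\delta_f)=1\qquad\text{for all }\lambda\in\Lambda .
\end{equation}

\smallskip
Now assume that $f_X$ is smoothly isotopic to the identity. The isotopy lifts
to a path of automorphisms of the twisted spin structure, leading from
$\tilde f$ to some $z\in\hat K$. The commutator of this path with an element of
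$\hat K$ is a path in the finite group $\hat K$, and so is constant. Hence the
whole path commutes with $\hat K$. It follows that $z$ is central, and that
$\CY$ is $K$-equivariantly isomorphic to the mapping torus of $z$.

By \ref{degree}(3), the mapping torus $\delta_z$ of $z$ acting on $\delta_Y$ is
another degree of $F_\CY$. Write $z=z_2z'$, where $z_2$ and $z'$ are powers of
$z$, the order of $z_2$ is a power of $2$, and the order of $z'$ is odd. Being
central, $z_2$ lies in the Sylow subgroup $K$. It acts on
$\mathrm{Hom}_K(\lambda,\delta_Y)$ as the scalar $\lambda(z_2)$, while $z'$
acts with determinant $1$. Writing $\lambda(z_2)=(-1)^{\varepsilon_\lambda}$,
we obtain $\nu_\lambda(\delta_z)=\varepsilon_\lambda m_\lambda$.

By \ref{degree}(1), $\delta_f=\delta_zL^\varepsilon$ for some
$\varepsilon\in\{0,1\}$. Equations (\ref{twist}) and (\ref{odd}) give
$$1\equiv(\varepsilon+\varepsilon_\lambda)\,m_\lambda\pmod 2
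\qquad\text{for all }\lambda\in\Lambda .$$
So all the $m_\lambda$ are odd. As $K$ is a nontrivial $2$-group, the set
$\Lambda$ has an even number of elements, and all other irreducible real
representations of $K$ have even dimension. Hence $\delta_Y$ has even
dimension. But by \ref{degree}(2) this dimension is congruent to $1$ modulo
$4$. This contradiction shows that $f_X$ is exotic.

\smallskip
Finally, suppose $g$ and $f_X^*g$ are joined by a path of metrics of positive
scalar curvature. Then $\CY$ has an invariant fibrewise metric of positive
scalar curvature. By \ref{analysis}(3) and (4), $F_\CY$ is equivalent to a
linear isomorphism, so $\delta_f$ equals $1$ or $L$. This gives
$\nu_\lambda(\delta_f)=0$ for every nontrivial $\lambda\in\Lambda$, which
contradicts (\ref{odd}).
\end{proof}

\end{document}
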